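\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\OO{\mathcal{O}}
\def\eps{\varepsilon}
\def\mf{\mathfrak}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rad}{rad}

\title{Counting dihedral quintic extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A quintic extension $L/k$ of number fields is \emph{dihedral} if its Galois closure has group $D_5$, of order $10$. The closure is then cyclic of degree $5$ over a quadratic extension $K/k$. By class field theory, the $L$ whose closure is unramified over $K$ correspond to the subgroups of index $5$ in the relative class group $\Cl(K/k)$, the kernel of the norm to $\Cl(k)$. To count dihedral quintic extensions one must therefore average the $5$-torsion in class groups. See \cite{klueners, CT} for this connection.

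One would like to know how many quintic fields have each Galois group. Bhargava \cite{bhargava.quintic} counted those with group $S_5$, and McGown, Thorne and Tucker \cite{MTT} deduced the distribution of their genus numbers. For $D_5$, Malle \cite{malle} predicts $\sim cX^{1/2}$ fields of discriminant up to $X$, and Cohen, Lenstra and Martinet \cite{CL, CM} predict the underlying class group averages. The analogues for $3$-torsion are theorems of Davenport and Heilbronn \cite{DH} over $\Q$, and of Datskovsky and Wright \cite{DW} over any number field. For $5$-torsion the published results are bounds. Over $\Q$, Kl\"uners \cite{klueners} placed the number of $D_5$-fields between $X^{1/2}$ and $X^{3/4+\eps}$, and the upper bound has since been lowered; see \cite{CT, FW, KT}. Heath-Brown and Pierce \cite{HP} bound the total $5$-torsion of the imaginary quadratic fields of discriminant up to $X$ by $X^{5/4+\eps}$.

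Let $k$ be any number field, and let $N_k(X)$ count the isomorphism classes of dihedral quintic extensions of $k$ whose relative discriminant has norm at most $X$. For a place $v$ of $k$, define
\[
 m_v=\frac1{10}\sum_{\phi\colon G_{k_v}\to D_5} q_v^{-d(\phi)/2},
\]
where $q_v$ is the size of the residue field and $d(\phi)$ is the discriminant exponent of the quintic \'etale algebra given by $\phi$. At an infinite place each summand is $1$.

Our first result is Malle's conjecture for $D_5$, with a constant of the shape proposed in \cite{bhargava.mass}.

\begin{theorem}\label{T:1}
For every number field $k$,
\[
 N_k(X)\sim\frac14\Bigl(\Res_{s=1}\zeta_k(s)\prod_{v\mid\infty}m_v\prod_{v\nmid\infty}(1-q_v^{-1})m_v\Bigr)X^{1/2}.
\]
If finitely many of the algebras $L\otimes k_v$ are prescribed, the formula holds with the sums $m_v$ restricted accordingly.
\end{theorem}

\begin{corollary}\label{C:genus}
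Among dihedral quintic extensions of $\Q$, those of genus number one have density
\[
 \frac{386}{387}\prod_{p\equiv1\ (5)}\frac{p^2+p}{p^2+p+2}\approx0.978.
\]
\end{corollary}

We also obtain the average predicted by Cohen, Lenstra and Martinet.

\begin{theorem}\label{T:2}
Let $K$ run over the quadratic extensions of $k$, ordered by discriminant, with prescribed completions at a finite set of places containing the infinite ones. If $u$ infinite places split in $K$, then the average of $\#\Cl(K/k)[5]$ is $1+5^{-u}$. In particular, the $K$ with $5\nmid\#\Cl(K/k)$ have lower density at least $1-5^{-u}/4$.
\end{theorem}

Both theorems come from a stronger one. Let $M$ be any $G_k$-module of order $5$, and let $\Sigma$ be a finite set of places containing the infinite ones. For $v\in\Sigma$, fix a character $\chi_v\colon G_{k_v}\to\{\pm1\}$ and a subgroup $\mathcal L_v\subseteq H^1(k_v,M\otimes\chi_v)$. For a quadratic character $\chi$ of $G_k$ with these local components, let $\Sel(\chi)\subseteq H^1(k,M\otimes\chi)$ consist of the classes that lie in $\mathcal L_v$ for $v\in\Sigma$ and are unramified elsewhere.

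\begin{theorem}\label{T:3}
When these $\chi$ are ordered by the norm of the conductor, the average of $\#\Sel(\chi)$ is
\[
 1+\prod_{v\in\Sigma}\frac{\#\mathcal L_v}{\#H^0(k_v,M\otimes\chi_v)}.
\]
\end{theorem}

For example, this gives the average size of the Selmer group of any isogeny of degree $5$ between abelian varieties over $k$, in a family of quadratic twists. For degree $3$ that average was found in \cite{BKLS}.

Finally, since $M$ is arbitrary, we can treat the Frobenius group $F_{20}$, provided that the discriminant field is fixed.

\begin{theorem}\label{T:4}
Let $k'$ be the quadratic subextension of a cyclic quartic extension of $k$. The number of quintic extensions of $k$ with Galois group $F_{20}$, discriminant field $k'$, and discriminant of norm at most $X$ is asymptotic to $cX^{1/2}$ for some $c>0$.
\end{theorem}

We parametrize cohomology classes by pairs of Bhargava's cubes \cite{bhargava.hcl}. These pairs form a linear section of codimension $4$ of the cone of pure spinors; over $\C$, such a section with an open $\SL_2\times\SL_2$-orbit appears in work of Liu and Manivel \cite{LM}. Over $\Q$ the cone has about $B^8$ integral points of size $B$ and the section about $B^4$, so square-root cancellation in the circle method would just fail. However, the exponential sum is an automorphic form in the minimal representation of $E_6$. We control it in the cusps by height functions in the manner of Eskin, Margulis and Mozes \cite{EMM}. We get further cancellation elsewhere from Ratner's shearing argument, made effective by a spectral gap as in Einsiedler, Margulis and Venkatesh \cite{EMV}. Marklof \cite{marklof} applied unipotent flows to classical theta sums in a similar spirit.

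Throughout, groups act on the right, and $c$ and $C$ denote small and large positive constants that may change from line to line.

\section{Pure spinors and pairs of cubes}\label{S:cubes}

A \emph{cube} is a trilinear form on three planes, each with a given basis. Fixing a vector in one plane leaves a $2\times2$ matrix, and minus its determinant is a quadratic form on that plane. The three forms have a common discriminant, which we write as $4D$.

Let $A_1,A_2$ be planes. Let $S$ be the space of pairs $(\varphi,\psi)$, where $\varphi$ is a cube on $A_1\times A_2\times A_1$ and $\psi$ is a cube on $A_1\times A_2\times A_2$. Write $Q_1,Q_2$ for the forms attached to the first two variables. Fixing the third variable gives a \emph{slice}, a bilinear form on $A_1\times A_2$. Let $\Omega\subset S$ consist of the nonzero pairs for which
\[
 Q_1(\varphi)=Q_1(\psi),\qquad Q_2(\varphi)=-Q_2(\psi),
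\]
and the slices of $\varphi$ are orthogonal to those of $\psi$ for the determinant form.

Then $S$ is a half-spin representation of the split group $\Spin_{10}$, and $\Omega$ is its cone of pure spinors. Indeed, under $\SL_4\times\SL_2\times\SL_2$ a half-spinor is a pair of vectors in a $4$-space together with a pair in the dual space. It is pure when the two pairs annihilate each other and have matching Pl\"ucker coordinates. Here those coordinates are $(Q_1,Q_2)$, on which the Hodge star acts with opposite signs.

The group $H=\SL(A_1)\times\SL(A_2)$ lies in $\Spin_{10}$. Let $W\subset S$ be the $12$-dimensional subspace on which each cube is symmetric in its repeated plane, and put
\[
 Y=\Omega\cap W,\qquad Y_D=\{s\in Y: D(s)=D\}.
\]
The dual of $S$ is $S'=U\oplus W'$, where $U\cong A_1\oplus A_2$ is the annihilator of $W$, and $W'$ is the sum of $W_1'=\Sym^2A_1\otimes A_2$ and $W_2'=A_1\otimes\Sym^2A_2$.

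For $D\ne0$, let $K$ be the quadratic algebra with basis $1,\sqrt D$, let $\chi_D$ be its character, and let $\im z$ be the coefficient of $\sqrt D$ in $z\in K$. Identifying both planes with $K$ gives the point
\[
 s_D=\bigl(\im(xyx'),\ \im(x\bar y\bar y')\bigr)\in Y_D.
\]

\begin{lemma}\label{L:orbit}
Let $s\in Y_D$ be defined over a field of characteristic $0$, with $D\neq0$. The planes can be identified with $K$ so that $s=(\im(\gamma_1xyx'),\im(\gamma_2x\bar y\bar y'))$ with $\gamma_i\in K^\times$. Geometrically $Y_D=s_DH$, and the stabilizer of $s_D$ is $\mu_5\otimes\chi_D$.
\end{lemma}

\begin{proof}
A form of discriminant $4D$ makes its plane a $K$-line, and negating the form conjugates the action. For these structures a cube is $\im$ of a $K$-trilinear map \cite[Section 3]{bhargava.hcl}. This proves the first claim. Over an algebraically closed field, we use $H$ to make $Q_1(\varphi)$ and $Q_2(\varphi)$ the norm form, and then the $\gamma_i$ have norm $1$. What remains of $H$ is the group of pairs $(\lambda,\mu)$ of elements of norm $1$. It multiplies $(\gamma_1,\gamma_2)$ by $(\lambda^2\mu,\lambda\mu^{-2})$. This map is surjective, with kernel $\{(\zeta,\zeta^{-2}):\zeta^5=1\}$.
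\end{proof}

To reach every module $M$ we twist this construction. The substitution $\iota(x,y)=(-\bar y,x)$ has order $4$ and does not depend on $D$. Applied to all three variables, it interchanges the two kinds of cube and preserves $\Omega$, $W$, $D$ and every $s_D$. It normalizes $H$ and its triangular subgroups, and it acts on the stabilizer of $s_D$ with order $4$. We may therefore write $M=\mu_5\otimes\rho$ with $\rho\colon G_k\to\F_5^\times=\langle\iota\rangle$, and twist everything by $\rho$. A quadratic $\rho$ can be absorbed into $\chi$, so we assume that $\rho$ is trivial or has order $4$.

The cocycle $\rho$ takes values in the stabilizer of $s_1$ in the group $\Spin_{10}\cdot\mathbb G_m$ of linear automorphisms of $\Omega$. This stabilizer is an extension of $\mathbb G_m$ by $\SL_5\ltimes\mathbb G_a^{10}$, so its $H^1$ is trivial. Hence the twist of $(S,\Omega)$ is isomorphic to $(S,\Omega)$, and we identify the two.

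From now on $H,U,W,W',Y$ denote the twisted objects. If $\rho\ne1$, then $H$ is quasi-split, so it is the restriction of scalars of $\SL_2$ from a quadratic extension of $k$. In either case $H$ has trivial $H^1$, and for every field $F\supseteq k$ we obtain
\begin{equation}\label{E:param}
 Y_D(F)/H(F)=H^1(F,M\otimes\chi_D),
\end{equation}
with stabilizers $H^0(F,M\otimes\chi_D)$. We call the orbit of $s_D$ \emph{trivial}.

Let $V$ be the vector representation of $\Spin_{10}$. We write $t\times t'\in V$ for the symmetric product on $S'$, so that $t\ne0$ is pure when $t\times t=0$, and we write $x\cdot t$ for Clifford multiplication. The following standard facts can be read off from the weights.
\begin{itemize}
\item If $\xi\in S$ is pure, then $V\cdot\xi\subset S'$ has dimension $5$, its nonzero elements are pure, and it is the annihilator of the tangent space to $\Omega$ at $\xi$.
\item If $t\in S'$ is pure, the vectors $u\times u$ with $t\times u=0$ span a space of dimension $5$.
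\item If $0\neq x\in V$ is isotropic and $x\cdot u=0$, then $u\times u$ is a multiple of $x$.
\end{itemize}
Let $\mf m=\mf{so}(V)\oplus\mf a$, where $\mf a$ acts on $S'$ by scalars, and let $\mf h$ be the Lie algebra of $H$.

\begin{lemma}\label{L:geom}
\begin{enumerate}
\item[(i)] The product $\times$ induces an isomorphism $\Sym^2U\to V$.
\item[(ii)] The projection $\Omega\to U^*$ is a submersion, and $\mf m\to\operatorname{Hom}(U,S')$ is injective. On $U$, the map $u\mapsto t\times u$ has rank at least $2$ for $t$ pure, and $u\mapsto x\cdot u$ has rank at least $3$ for $x\neq0$ isotropic.
\item[(iii)] The stabilizer of $U$ in $\mf m$ is $\mf h\oplus\mf a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements are geometric, so we take $\rho=1$ and work over $\Q$. Identify $S'$ with $S$ as an $H$-module. Then $U$ consists of the pairs of cubes that are alternating in the repeated plane. On $(a,b)\in A_1\oplus A_2=U$, the three components of the equations of $\Omega$ are nonzero multiples of $a^2$, $b^2$ and $a\otimes b$. This gives (i). In particular $U$ contains no pure spinor, and (ii) follows from the three facts above and the faithfulness of $\mf m$ on $V$.

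The stabilizer in (iii) embeds in $\mf{gl}(U)$, and it preserves up to scalars the quadratic form on $V=\Sym^2U$. Write an element of $\Sym^2U$ in $2\times2$ blocks $x_{ij}$. By $H$-invariance the form is $c_1\det x_{11}+c_0\det x_{12}+c_2\det x_{22}$, and $c_1c_2<0$ because its signature is $(5,5)$.

Quadratic forms on $\Sym^2U$ that vanish on squares correspond equivariantly to quadratic forms on $\wedge^2U$ modulo the Pl\"ucker form. Ours corresponds to $c_1p_1^2+c_0p_1p_2+c_2p_2^2$, where $p_i$ is the coordinate on $\wedge^2A_i$. This has rank $2$, whereas adding a nonzero multiple of the Pl\"ucker form gives rank at least $4$. So the stabilizer preserves the span of $p_1,p_2$, and hence lies in $\mf{gl}(A_1)\oplus\mf{gl}(A_2)$. As $c_1c_2\ne0$, it scales $p_1$ and $p_2$ equally.
\end{proof}

\section{Counting pure spinors with specified local conditions}

Let $d=[k:\Q]$, let $\A$ be the adeles of $k$, and let $e(\cdot)$ be the standard character of $\A/k$. We use self-dual measures on the $k_v$, and the resulting Tamagawa measures on varieties with a gauge form. Thus $H(k)\backslash H(\A)$ has volume $1$. The cone $\Omega$ has an invariant gauge form, homogeneous of degree $8$. By Lemma~\ref{L:geom}, it induces one on $Y$ of degree $4$. A positive real number is regarded as an idele, placed at every infinite place.

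We fix a fundamental domain $\mathcal F$ for $H(k)\backslash H(\A)$ inside a Siegel set. Its elements are $h'th''$, with $h',h''$ in fixed compact sets, $h'$ triangular, and
\[
 t=\bigl(\operatorname{diag}(t_1,t_1^{-1}),\operatorname{diag}(t_2,t_2^{-1})\bigr),\qquad t_1,t_2\ge1.
\]
Here $t_1=t_2$ if $\rho\ne1$. The measure is $\ll(t_1t_2)^{-2d}\,d^\times t$. Let $\mathcal F(T)$ be the part where $t_1,t_2\le T$.

Let $\Sigma$ be a sufficiently large finite set of places. For $v\notin\Sigma$, with uniformizer $\varpi$, put
\[
 \sigma_v(s)=\sum_{i\ge0}q_v^{2i}\,\mathbf 1\bigl(s\in\varpi^iS(\OO_v)\bigr).
\]
We call $f=f_\Sigma\prod_{v\notin\Sigma}\sigma_v$ \emph{admissible} if $f_\Sigma\in C_c^\infty(S(k_\Sigma))$ and every point of its support is nonzero and integral at the finite places of $\Sigma$, and has both cubes nonzero under each embedding $k\to\C$.

\begin{theorem}\label{T:counting}
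For admissible $f$ there is $\delta>0$ such that
\[
 \int_{\mathcal F(B^{3/20})}\sum_{s\in Y(k)}f(sh/B)\,dh=B^{4d}\int_{Y(\A)}f+O(B^{4d-\delta}).
\]
\end{theorem}

The proof occupies the rest of this section.

\subsection*{The theta function}

Let $G$ be the split simply connected group of type $E_6$, with simple roots $\beta_i$ and fundamental weights $\omega_i$ in Bourbaki's numbering. The parabolic attached to $\beta_6$ has Levi algebra $\mf m$ and unipotent radical $\{n(\alpha):\alpha\in S'\}$. Let $a_B$ be the positive central element of the Levi with $n(\alpha)a_B=a_Bn(B\alpha)$. With suitable normalizations, $n(\alpha)$ acts on the fundamental representations $V_1=k\oplus S'\oplus V$, $V_6=V\oplus S\oplus k$ and $V_2=\mf g=S\oplus\mf m\oplus S'$ by
\begin{align*}
 (q,t,x)&\mapsto(q,\ t+q\alpha,\ x+2t\times\alpha+q\,\alpha\times\alpha),\\
 (x,s,r)&\mapsto(x,\ s+x\cdot\alpha,\ r+\langle s,\alpha\rangle+\langle x,\alpha\times\alpha\rangle),\\
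 (\xi,m,t)&\mapsto(\xi,\ m+[\xi,\alpha],\ t+[m,\alpha]+\tfrac12[[\xi,\alpha],\alpha]).
\end{align*}
The element $a_B$ acts by $(B^{-4/3},B^{-1/3},B^{2/3})$, $(B^{-2/3},B^{1/3},B^{4/3})$ and $(B^{-1},1,B)$ respectively. Modulo multiples of $\alpha$, the bracket $[[\xi,\alpha],\alpha]$ is a fixed nonzero multiple of $(\alpha\times\alpha)\cdot\xi$. By Lemma~\ref{L:geom}(i),
\begin{equation}\label{E:bracket}
 \{[[\xi,\alpha],\alpha]:\alpha\in U\}\ \text{ spans }\ V\cdot\xi\ \text{ modulo }U.
\end{equation}
Note that $\dim V\cdot\xi\ge5$ for every $\xi\ne0$.

For $i\in\{1,2,6\}$, let $\mathcal C_i\subset\mathbb P(V_i)(k)$ be the orbit of the highest weight line. Let $\|yg\|$ be the usual adelic height, a product of normalized local norms, and let $\|g\|$ be an adelic norm on $G(\A)$. Put $\kappa_1=\kappa_6=3$ and $\kappa_2=2$, write $\kappa(y)=\kappa_i$ for $y\in\mathcal C_i$, and define
\[
 \Psi(g)=\max_{y\in\mathcal C_1\cup\mathcal C_2\cup\mathcal C_6}\|yg\|^{-\kappa(y)}.
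\]
Then $\Psi(gg')\ll\Psi(g)\|g'\|^C$. If $g$ lies in a Siegel set and has torus component $a$, then $\Psi(g)\asymp\max_ia^{\kappa_i\omega_i}$, where $a^\omega=|\omega(a)|_\A$. We record that
\begin{equation}\label{E:weights}
 3\omega_1=\omega_4+\beta_3+2\beta_1,\qquad 3\omega_6=\omega_4+\beta_5+2\beta_6,\qquad 2\omega_2=\omega_4+\beta_2.
\end{equation}
Let $y_0=(1,0,0)\in\mathcal C_1$.

\begin{lemma}\label{L:theta}
The Eisenstein series $\sum_{y\in\mathcal C_1}\|yg\|^{-w}$ is regular at $w=3$. Its value $\theta(g)$ there has the following properties.
\begin{enumerate}
\item[(i)] $\theta\ll\Psi^{1+\eps}$.
\item[(ii)] $\theta(a_Bg)=\|y_0a_Bg\|^{-3}+O(B^{4d-1/2}\|g\|^C)$ for $B\geq1$.
\item[(iii)] For $h\in\Spin_{10}(\A)$, the nonconstant part of $\alpha\mapsto\theta(n(\alpha)ha_B)$ is
\[
 B^{-4d}\sum_{s\in\Omega(k)}F(sh/B)\,e(\langle s,\alpha\rangle),\qquad F=\prod_vF_v.
\]
Here $F_v$ is a smooth function of the norm of $s\ne0$. It is nonzero if $v$ is infinite or $s$ is integral, and $F_v=\sigma_v$ for $v\notin\Sigma$.
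\end{enumerate}
\end{lemma}

\begin{proof}
This is the spherical vector of the minimal representation \cite{GRS, GMV}, and we recall how its properties arise. By Langlands' formula, the constant term along the Borel is a sum over the order ideals in the poset of the $16$ positive roots involving $\beta_1$. Each root of height $j$ in the ideal contributes a factor $\zeta_k^*(w-j)/\zeta_k^*(w-j+1)$, where $\zeta_k^*$ is the completed zeta function. At $w=3$ this factor has a simple pole for $j=2$, equals $-1$ for $j=3$, vanishes for $j=4$, and is otherwise finite and nonzero. There is one root of each height $1,2,3$, and there are two of height $4$. So seven terms survive, and the poles of two of them cancel. The exponents are
\[
 3\omega_1,\quad 3\omega_1-2\beta_1,\quad \omega_4\ (\text{with a logarithm}),\quad 2\omega_2,\quad 3\omega_6-2\beta_6,\quad 3\omega_6.
\]
The first has coefficient $1$, and the last has nonzero coefficient. This proves regularity, and (i) follows from \eqref{E:weights} and \cite[Lemma I.4.1]{MW}. The derivatives of $\theta$ obey the same bound.

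By the mean value theorem, $\theta$ differs on a Siegel set from its constant term along the parabolic attached to $\beta_1$ by $O(a^{-\beta_1/d}\Psi^{1+\eps})$. Applying the same lemma of \cite{MW} to the remaining exponents of that constant term gives
\[
 \theta-a^{3\omega_1}\ll\Psi^\eps\bigl(a^{-\beta_1/d}\Psi+a^{3\omega_6}+a^{2\omega_2}\bigr).
\]
At $a_B$, the point $y_0$ has height $B^{-4d/3}$. The heights on $\mathcal C_1\setminus\{y_0\}$, $\mathcal C_6$ and $\mathcal C_2$ are $\gg B^{-d/3}$, $B^{-2d/3}$ and $B^{-d}$ respectively. This gives (ii) when $\|g\|\le B^c$, and otherwise (ii) follows from (i).

The exponents show that $\theta$ is square-integrable with subregular Satake parameter, so it generates the minimal representation. By \cite[Theorem A]{GGKPS}, its Fourier coefficient at $s\ne0$ vanishes unless $s$ is pure, and is then a translate of a Whittaker coefficient whose character is supported on $\beta_6$. Only the last two exponents contribute to that coefficient. It is therefore a nonzero multiple of a Fourier coefficient of the spherical Eisenstein series on $\SL_2$ at the point $3/2$. These coefficients are products of $K$-Bessel functions and divisor sums, which gives (iii).
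\end{proof}

\subsection*{Bounds in the cusps}

Only a few $y$ can compete for the maximum that defines $\Psi$.

\begin{lemma}\label{L:few}
If $\Lambda\geq2$ and $\Psi(g)\ge\Lambda^{C}$, then the terms $\|yg\|^{-\kappa(y)}$ exceeding $\Psi(g)/\Lambda$ have sum $O(\Psi(g)\log\Lambda)$.
\end{lemma}

\begin{proof}
Take $g$ in a Siegel set. Apart from the top $\kappa_i$ weights, every weight of $V_i$ is at most $\nu_i$, where
\[
 \nu_1=\omega_1-\beta_1-\beta_3-\beta_4,\quad \nu_6=\omega_6-\beta_6-\beta_5-\beta_4,\quad \nu_2=\omega_2-\beta_2-\beta_4.
\]
Each $\omega_4-\kappa_i\nu_i$ is a nonnegative combination of simple roots that involves $\beta_4$. With \eqref{E:weights} this gives $\Psi a^{-\kappa_i\nu_i}\gg\max_ja^{\beta_j}\gg\Psi^c$. So the $y$ in question lie in the span of the top $\kappa_i$ weight spaces. They satisfy $\|yg\|\gg a^{-\omega_i}\|y\|$, and hence $\|y\|\ll\Lambda$. Finally, the sum of $\|y\|^{-\kappa}$ over the points of $\mathbb P^{\kappa-1}(k)$ of height $O(\Lambda)$ is $O(\log\Lambda)$.
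\end{proof}

In the next lemma $v$ is an infinite place of degree $d_v$, and $|\cdot|$ is a Euclidean norm.

\begin{lemma}\label{L:local}
Let $\lambda\ge2$, and let $c_0>0$ be a sufficiently small constant.
\begin{enumerate}
\item[(i)] If $t\in S'(k_v)$ has component $t'$ in $W'$, then
\[
 \int_{U(k_v)}|y_0n(t+z)a_\lambda|^{-3d_v}\,dz\ll(1+\lambda|t'|)^{-d_v/2}.
\]
\item[(ii)] Let $y$ be a unit vector in the highest weight cone of $V_i(k_v)$. If $i=1$, assume that its first coordinate has $|q|<c_0$. Then, with $e_1=e_6=1$ and $e_2=2/3$,
\[
 \int_{z\in U(k_v),\,|z|\le1}|yn(z)a_\lambda|^{-\kappa_id_v}\,dz\ll\lambda^{-e_id_v}\log\lambda.
\]
\end{enumerate}
\end{lemma}

Every vector excluded from (ii) has the form $q\,y_0n(t)$, and so is covered by (i).

\begin{proof}
We write out the real case. In the complex case all the powers are squared.

The integral in (i) equals $\int|y_0n(\lambda t'+z)|^{-3}dz$, and the norm here is $\gg1+\lambda|t'|$. It suffices to show that the set $\mathcal E$ where the norm is at most $r$ has measure $O(r^2\log 2r)$. This set lies in a ball of radius $O(r)$. If it contains the vertices of a parallelogram with sides $z_1,z_2$, then $|z_1||z_2|\ll|z_1\times z_2|\ll r$ by Lemma~\ref{L:geom}(i). Hence
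\[
 \vol(\mathcal E)^2=\int\vol\bigl(\mathcal E\cap(\mathcal E-z_1)\bigr)dz_1\ll r^2\vol(\mathcal E)+\int_{\sqrt r\le|z_1|\ll r}\frac{r^4}{|z_1|^4}\,dz_1,
\]
which gives the bound.

For (ii), call the integral $I$, and let $y^{(1)},y^{(2)}(z),y^{(3)}(z)$ be the components of $yn(z)$. If the first two components of $y$ are small, then $|y^{(3)}(z)|\gg1$ and $I\ll\lambda^{-2}$. Otherwise we are in one of two cases: (a) $|y^{(1)}|\gg1$, or (b) $|y^{(2)}(z)|\gg1$ and $y^{(1)}$ is as small as we please. The rank bounds used below are uniform, by compactness.

For $i=1$ only (b) occurs, and $t$ is close to a pure spinor. By Lemma~\ref{L:geom}(ii), the set where $|y^{(3)}(z)|\le r$ has measure $O(r^2)$. So $I\ll\int(\lambda^{-1/3}+\lambda^{2/3}|y^{(3)}(z)|)^{-3}dz\ll\lambda^{-1}$.

For $i=6$, case (b) gives $I\ll\lambda^{-1}$ at once. In case (a), the set where $|y^{(2)}(z)|\le r$ has measure $O(r^3)$. So $I\ll\int(\lambda^{-2/3}+\lambda^{1/3}|y^{(2)}(z)|)^{-3}dz\ll\lambda^{-1}\log\lambda$.

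For $i=2$, in case (b) the map $z\mapsto[m,z]$ is nonzero. So $|y^{(3)}(z)|\le r$ on a set of measure $O(r)$, and $I\ll\lambda^{-1}$. In case (a), $\xi$ is pure. The kernel of $[\xi,\cdot]$ on $S'$ annihilates the tangent space $[\mf m,\xi]$, so it equals $V\cdot\xi$ and meets $U$ trivially. Thus $|y^{(2)}(z)|\le r$ on a set of measure $O(r^4)$. By \eqref{E:bracket}, the quadratic parts of the coordinates of $y^{(3)}(z)$ span a space of dimension at least $5$, which must contain a form of rank at least $2$. Thus $|y^{(3)}(z)|\le r$ on a set of measure $O(r\log(2+1/r))$. The set where $|yn(z)a_\lambda|\le r$ is empty unless $r\gg\lambda^{-1}$, and it has measure $\ll\min(r^4,r\lambda^{-1}\log\lambda)$. This gives $I\ll\lambda^{-2/3}\log\lambda$.
\end{proof}

Let $\T=U(k)\backslash U(\A)$.

\begin{lemma}\label{L:L1}
For $h\in\mathcal F(B^{3/20})$ we have
\[
 \int_\T\Psi(n(\alpha)ha_B)\,d\alpha\ll B^\eps\bigl(1+(t_1t_2)^{2d}B^{-d/15}\bigr).
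\]
For $h=1$ the integral is $O(B^\eps)$.
\end{lemma}

\begin{proof}
Say $t_1\ge t_2$. Then $t^{\pm1}$ has norm $O(t_1^2t_2)$ on $V_1$ and $V_6$, and $O(t_1^3t_2)$ on $V_2$. Put
\[
 \Delta=1+t_1^6t_2^3B^{-1}+t_1^6t_2^2B^{-2/3}\ll1+(t_1t_2)^2B^{-1/15}.
\]
Fix a large $N$, and let $\lambda=B^{1/N}$ and $b=(ta_B)^{1/N}$. We claim that for every $g$,
\[
 \int_{z\in U(k_\infty),\,|z|\le1}\Psi(gn(z)b)\,dz\ll\lambda^\eps\Delta^{d/N}\Psi(g)+\lambda^C,
\]
with $C$ independent of $N$. This is trivial if $\Psi(g)$ is at most a fixed power of $\lambda$. Otherwise the $y$ attaining $\Psi(gn(z)b)$ is among those of Lemma~\ref{L:few}, with $\Lambda=\lambda^{O(1)}$. We sum over these $y$ and apply Lemma~\ref{L:local} at each infinite place. In part (i) the factor $t^{1/N}$ costs nothing, since $H$ fixes $y_0$ and preserves volume on $U$. In part (ii) we use its operator norm. This proves the claim.

The function $\Psi$ is bounded on the points $n(\alpha)h'$. For each $j$, the distribution of $n(\alpha)h'b^j$ is invariant under right translation by $n(z)$. So we may apply the claim $N$ times. The loss is $B^{\eps+C/N}$, and $N$ is arbitrary.
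\end{proof}

The major arcs come from the set $\mathcal V=\{y_0n(\alpha):\alpha\in U(k)\}$. We next show that large values from any other source are negligible.

\begin{lemma}\label{L:tail}
For $2\le R\le B$, let $\mathcal B$ be the set of $\alpha\in\T$ for which $\Psi(n(\alpha)a_B)$ exceeds $R$ and is attained at some $y\notin\mathcal V$. Then $\int_{\mathcal B}\Psi(n(\alpha)a_B)\,d\alpha\ll B^\eps R^{-c}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a small power of $R$, and put $B'=B/\lambda$ and $g_\alpha=n(\alpha)a_{B'}$. Call $y$ \emph{$j$-significant} for $g$ if
\[
 \Psi(g)\ge R\lambda^{-j}\quad\text{and}\quad\|yg\|^{-\kappa(y)}\ge\Psi(g)\lambda^{-j}.
\]
Only bounded $j$ will occur. By Lemmas~\ref{L:few} and~\ref{L:L1},
\begin{equation}\label{E:sig}
 \int_\T\ \sum_{y\ j\text{-significant for }g_\alpha}\|yg_\alpha\|^{-\kappa(y)}\,d\alpha\ll B^\eps.
\end{equation}

In the integral to be bounded, replace $n(\alpha)a_B$ by $g_\alpha n(z)a_\lambda$ and average over $|z|\le1$. The maximizing $y$ is $O(1)$-significant for $g_\alpha$. By Lemma~\ref{L:local}, the average over $z$ gains a factor $\lambda^{-1/4}$, unless $y=y_0n(t)$ and, at every infinite place,
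\[
 B'|t+\alpha|\ll1\quad\text{and}\quad B'|t'|\le\lambda^{-1/2}.
\]
For these exceptional terms it loses at most a constant. They have $t'\ne0$, since $y\notin\mathcal V$.

We unfold the sum over $t$ modulo $U(k)$. Consider pairs $p=(t,\alpha_f)$ with $0\ne t\in W'(k)$ and $\alpha_f\in U(\A_f)/U(\widehat\OO)$. Give $p$ the weight $\|y_0n(t+\alpha_f)\|_f^{-3}$, where the height is taken over the finite places. Let $\mathcal P(j,r)$ be the set of $p$ such that $B'|t|\le r$ at all infinite places and $y_0n(t)$ is $j$-significant for $n(\alpha_f)a_{B'}$. The exceptional terms contribute at most a constant times the weight of $\mathcal P(j,\lambda^{-1/2})$, for some bounded $j$. Conversely, integrating over $B'|\alpha_\infty|\le1$ in \eqref{E:sig} shows that $\mathcal P(j',1)$ has weight $O(B^\eps)$ for bounded $j'$.

Now $H(k)$ contains a diagonal copy of $\SL_2(\Q)$, under which $W'$ is geometrically two copies of $\Sym^3\oplus\Sym^1$. Take a free group of rank $2$ inside a small congruence subgroup of $\SL_2(\Z)$. It permutes the pairs $p$ and preserves their weights. Its stabilizers are unipotent, hence cyclic. So each orbit is a $4$-regular graph with at most one cycle. In such a graph any $m$ vertices meet at least $3m$ edges, and those edges have at least $3m$ endpoints.

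Applying all words of length at most $l$ therefore multiplies the weight of a set by at least $3^l$. For $l=\lfloor c\log\lambda\rfloor$, these words carry $\mathcal P(j,\lambda^{-1/2})$ into $\mathcal P(j+1,1)$. Hence the former set has weight $O(B^\eps\lambda^{-c})$.
\end{proof}

Put $\Theta(g)=\sum_{y\in\mathcal V}\|yg\|^{-3}$.

\begin{lemma}\label{L:major}
Let $R=B^\eta$ with $\eta>0$ small and fixed, and let $E=\theta\mathbf 1_{\Psi>R}-\Theta$. Then
\[
 \int_\T|E(n(\alpha)a_Bg)|\,d\alpha\ll R^{-c}\|g\|^C.
\]
\end{lemma}

\begin{proof}
For $z\in U(\A)$, Lemma~\ref{L:geom}(i) gives $\|y_0n(z)\|\asymp\|(1,z)\|^2$. So $\int_{U(\A)}\|y_0n(z)\|^{-w}dz$ converges for $w>5/2$. Its value at $w=3$ is $\int_\T\Theta(n(\alpha)a_B)\,d\alpha$. With Lemmas~\ref{L:theta}(i) and~\ref{L:L1}, this settles the case where $\|g\|$ exceeds a small power of $R$. We assume the contrary.

Let $\mf M$ be the set of $\alpha\in U(\A)$ with $\|y_0n(B\alpha)\|\le R$. It has measure $O(R^CB^{-4d})$, it injects into $\T$, and $\Psi(n(\alpha)a_Bg)>R$ on it. By Lemma~\ref{L:theta}(ii), on $\mf M$ the term $y=y_0$ of $\Theta$ cancels $\theta$, with total error $O(B^{-1/2}R^C)$. All the rest of $\Theta$, on or off $\mf M$, has integral $O(R^{-1/4}\|g\|^C)$.

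Off $\mf M$ we bound $\theta\mathbf 1_{\Psi>R}$ by $B^\eps\|g\|^C\Psi(n(\alpha)a_B)$, restricted to $\Psi(n(\alpha)a_B)>R^{1/2}$. If this maximum is attained in $\mathcal V$, it is at most $\Theta(n(\alpha)a_B)$, which we have just treated. Otherwise Lemma~\ref{L:tail} applies.
\end{proof}

\subsection*{Cancellation outside the cusps}

For admissible $f$, choose the Schwartz--Bruhat function $\phi_f$ on $S'(k_\Sigma)$ whose Fourier transform is $f_\Sigma/\prod_{v\in\Sigma}F_v$. Put $\theta_f(g)=\int\theta(gn(z))\phi_f(z)\,dz$. By Lemma~\ref{L:theta}(iii),
\begin{equation}\label{E:thetaf}
 \theta_f(n(\alpha)ha_B)=B^{-4d}\sum_{s\in\Omega(k)}f(sh/B)\,e(\langle s,\alpha\rangle).
\end{equation}
The functions $\theta$ and $\Theta$ have the same spherical Hecke eigenvalues. We fix a smooth, compactly supported spherical kernel whose convolution fixes both. Let $\mathcal K_f$ be this convolution followed by the averaging against $\phi_f$, so that $\theta_f=\mathcal K_f\theta$. It is right convolution with a smooth, rapidly decreasing function. In particular, if $|\vartheta|\le1$, then each derivative of $\mathcal K_f\vartheta$ is $O(1)$.

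Let $J=H\ltimes n(U)$.

\begin{lemma}\label{L:shear}
There is $\delta>0$ such that, for all measurable $\vartheta$ on $G(k)\backslash G(\A)$ with $|\vartheta|\le1$,
\[
 \int_{J(k)\backslash J(\A)}(\mathcal K_f\vartheta)(ja_B)\,dj\ll_fB^{-\delta}.
\]
\end{lemma}

\begin{proof}
In this proof, groups and Lie algebras are taken over $k_\infty$. By strong approximation, $\mathcal K_f\vartheta$ is a function on a fixed congruence quotient $\Gamma\backslash G$. We are integrating it against the invariant probability measure $\mu$ on the closed $J$-orbit $Z=\Gamma Ja_B$. This orbit has volume $\asymp B^{4d}$.

\emph{Test functions.} The complexification of $\mf g$ is a sum of copies $\mf g_\tau$ indexed by the embeddings $\tau\colon k\to\C$. Differentiating $\mathcal K_f\vartheta$ along $w\in W'_{i,\tau}$ multiplies $f$ by a linear form in $s$. As $w$ runs over a basis of $W'_{i,\tau}$, these forms have no common zero on the support of $f$. So for each $(i,\tau)$ there are admissible $f_w$ with
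\begin{equation}\label{E:deriv}
 \mathcal K_f\vartheta=\sum_ww\,(\mathcal K_{f_w}\vartheta).
\end{equation}
Let $\mathcal D_l$ be the finite set of derivatives of order at most $l$, in a fixed basis of $\mf g$, of all the functions $\mathcal K_{f_w}\vartheta$. Define seminorms
\[
 \|x\|_l=\max_{\phi\in\mathcal D_l}|\mu(x\phi)|\ll|x|
\]
on the complexified Lie algebra. Since $\mu$ is $J$-invariant, they vanish on $\mf j$, and $\|[x,j]\|_l\ll\|x\|_{l+1}$ for bounded $j\in\mf j$. We fix a large $l$.

\emph{Generic points.} Fix finitely many nilpotent elements $X$ that generate $\mf h$, each nonzero in every simple factor. Their flows on $Z$ are mixing with a polynomial rate for smooth functions. On the $U$-invariant functions, this is the spectral gap for congruence quotients of $\SL_2$ \cite{GJ}. On their orthogonal complement, it follows because a unitary representation of $\SL_2(F)\ltimes F^2$ without $F^2$-fixed vectors is tempered on $\SL_2(F)$; see \cite[Chapter V]{HT}. The rate does not depend on $B$, as $a_B$ commutes with $H$.

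Let $T_0=B^{1/200}$. Call $x\in Z$ \emph{generic} if
\begin{equation}\label{E:generic}
 \Bigl|\int_0^1u^j\phi\bigl(x\exp(uTX)\bigr)\,du-\frac{\mu(\phi)}{j+1}\Bigr|\le T^{-c}
\end{equation}
for all our $X$, all $\phi\in\mathcal D_{l+1}$, all $0\le j\le8$, and all powers of two $T\ge T_0$. By Chebyshev's inequality, the generic points have measure $1-o(1)$.

\emph{Two nearby generic points.} Choose a graded $H$-invariant complement $\mf r=\mf a\oplus\mf r'$ to $\mf j$ in $\mf g$. It has real dimension $68d$. The space $\mf r'$ has no nonzero $H$-fixed vector, since $S$, $S'$ and $\wedge^2V$ have none. Fix a small ball $\mathcal N$ about the identity in $J$. Let $Z'$ be the set of $x\in Z$ such that $xj$ is generic for nine tenths of the $j\in\mathcal N$. Then $\mu(Z')\ge1/2$.

Consider the map $(x,r)\mapsto x\exp r$, for $x\in Z'$ and $r\in\mf r$ with $|r|\le B^{-1/20}$. Its Jacobian is $\asymp1$ and its domain has volume $\gg B^{4d-68d/20}$. Since $\Gamma\backslash G$ has finite volume, it is not injective. We obtain $x_1$ and $x_2=x_1g$ in $Z'$, with $g\notin J$ at distance $O(B^{-1/20})$ from the identity. For $j\in\mathcal N$, write $gj'=j\exp r$ with $j'\in J$ near $j$ and $r\in\mf r$ small. The map $j\mapsto j'$ is $C^1$-close to the identity. So we can choose $j$ with $x=x_1j$ and $x'=x_2j'$ both generic. Then
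\[
 x'=x\exp r,\qquad r\in\mf r,\qquad 0<|r|\ll B^{-1/20}.
\]

Moreover $r\notin\mf a$. Otherwise $a=\exp r$ would normalize $J$ and preserve $Z$, so $aJ$ would meet $\Gamma$. The determinant of $a$ on $U$ would then be a unit of $k$ close to $1$ at every infinite place. It would equal $1$, forcing $r=0$.

\emph{Shearing.} It follows that one of our $X$ does not commute with $r$. Write
\[
 \exp(-uTX)\,r\exp(uTX)=\sum_{j=0}^4u^jp_j,\qquad p_0=r,\quad p_1,\dots,p_4\in\mf r'.
\]
Let $\epsilon_0$ be a small negative power of $B$. Choose a power of two $T$ with $\max_{j\ge1}|p_j|\asymp\epsilon_0$. Then $T\gg(\epsilon_0/|r|)^{1/4}$, so $T\ge T_0$. Apply \eqref{E:generic} at $x$ and at $x'$, and use Taylor's formula to first order. For $\phi\in\mathcal D_l$ and $0\le i\le4$ we find
\[
 \sum_{j=0}^4\frac{\mu(p_j\phi)}{i+j+1}\ll\epsilon_0^2+T_0^{-c}\ll\epsilon_0^2.
\]
The Hilbert matrix is invertible, so some unit vector $p\in\mf r'$ has $\|p\|_l\ll\epsilon_0$.

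\emph{Moving into $W'$.} Let $\gamma$ be the minimum over $(i,\tau)$ of the maximum of $\|w\|_0$ over unit vectors $w\in W'_{i,\tau}$. By \eqref{E:deriv}, it suffices to bound $\gamma$. Choose $\tau$ such that the component of $p$ in $\mf g_\tau$ has size $\gg1$. Write that component as $p_-+p_\circ+p_+\in S\oplus\mf m\oplus W'$. We now take brackets with $\mf j_\tau$, which kill the other components.

The modules $W_1'$ and $W_2'$ are irreducible, nontrivial and not isomorphic. Hence, given $w\in S'$ of size $1$ modulo $U$, bounded combinations of iterated brackets with $\mf h_\tau$ produce a basis of one of the $W'_{i,\tau}$ modulo $U$. By \eqref{E:bracket}, some $[[p_-,\alpha],\alpha]$ with $\alpha\in U$ bounded has size $\gg|p_-|$ modulo $U$. By Lemma~\ref{L:geom}(iii), some $[p_\circ,\alpha]$ has size $\gg|p_\circ|$ modulo $U$. Taking two, one and no brackets with $U$ therefore gives
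\[
 \gamma|p_-|\ll\epsilon_0,\qquad \gamma|p_\circ|\ll\epsilon_0+|p_-|,\qquad \gamma|p_+|\ll\epsilon_0+|p_-|+|p_\circ|.
\]
Since $\gamma\ll1$, we conclude that $\gamma^3\ll\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:counting}]
By \eqref{E:thetaf},
\[
 B^{-4d}\sum_{s\in Y(k)}f(sh/B)=\int_\T\theta_f(n(\alpha)ha_B)\,d\alpha.
\]
Take $R=B^\eta$ with $\eta$ small, and write $\theta=\theta\mathbf 1_{\Psi\le R}+\Theta+E$. Let $\eta'$ be much smaller than $\eta$.

By Lemma~\ref{L:L1}, the region $\mathcal F(B^{3/20})\setminus\mathcal F(B^{\eta'})$ contributes $O(B^{-c})$ to the integrals of both $\theta_f$ and $\mathcal K_f(\theta\mathbf 1_{\Psi\le R})$. The latter function is $O(R^2)$, so the complement of $\mathcal F(B^{3/20})$ contributes $O(B^{-c})$ to its integral as well. Its integral over all of $\mathcal F\times\T$ is $O(R^2B^{-\delta})$ by Lemma~\ref{L:shear}. On $\mathcal F(B^{\eta'})$, Lemma~\ref{L:major} disposes of $E$.

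Only $\Theta$ remains. Unfolding gives, independently of $h$ and $B$,
\[
 \int_\T(\mathcal K_f\Theta)(n(\alpha)ha_B)\,d\alpha=\int_{U(\A)}\Phi(z)\,dz,\qquad
 \Phi(z)=\int\|y_0n(z+z')\|^{-3}\phi_f(z')\,dz'.
\]
By Lemma~\ref{L:theta}(ii) and \eqref{E:thetaf},
\[
 \Phi(z)=\lim_{B\to\infty}B^{-8d}\sum_{s\in\Omega(k)}f(s/B)\,e(\langle s/B,z\rangle)=\int_{\Omega(\A)}f(s)\,e(\langle s,z\rangle)\,ds.
\]
The last equality is the equidistribution of rational points on the cone over a flag variety. It follows from the first pole of the Eisenstein series on $\Spin_{10}$ \cite{FMT, peyre}. The constant is $1$ because $\Spin_{10}$ and $\SL_5\ltimes\mathbb G_a^{10}$ have Tamagawa number $1$. Spinors divisible by an ideal $\mf b$ contribute $O(N\mf b^{2-8})$ to the corresponding term of $\prod\sigma_v$, so the weights cause no difficulty.

Finally, $\Omega\to U^*$ is a submersion, so Fourier inversion at each place gives $\int_{U(\A)}\Phi=\int_{Y(\A)}f$. At $v\notin\Sigma$ we apply it separately to the spinors exactly divisible by $\varpi^i$. Their densities on $U^*$ are $O(q_v^{2i-4i})$, so the results may be summed.
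\end{proof}

\section{The arithmetic of the orbits}

We first count the integral points in a local orbit. Let $v\notin\Sigma$ and $q=q_v$. Let $\breve k$ be the completed maximal unramified extension of $k_v$, with ring of integers $\breve\OO$. As $\Sigma$ is large, $v\nmid10$ and our twist is trivial over $\breve\OO$.

\begin{lemma}\label{L:lattices}
Let $s\in Y_D(k_v)$ with $D\neq0$ and $m=\lfloor v(D)/2\rfloor\geq0$. Let $\nu(s)$ be the number of $h\in H(k_v)/H(\OO_v)$ with $sh$ integral. Then $\nu(s)\ll(m+1)^4q^{2m/3}$, with an absolute constant.

If $m=0$, then $\nu(s)=1$ when the class of $s$ is unramified, and $\nu(s)=0$ otherwise. In this case every integral $s$ lies in $s_DH(\breve\OO)$.
\end{lemma}

\begin{proof}
By Lang's theorem, we must count the Frobenius-fixed pairs of lattices of determinant $1$ over $\breve\OO$ on which $s$ is integral. Write $D=\varpi^{2m}D_0$ and $R_i=\breve\OO[\varpi^i\sqrt{D_0}]$. Take $s$ in the form given by Lemma~\ref{L:orbit}, with $\im$ now denoting the coefficient of $\sqrt{D_0}$.

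The two lattices have the form $\lambda R_i$ and $\mu R_j$. Put $l=\min(i,j)$. The dual of $R_l$ under $\im$ is $\varpi^{-l}R_l$, so integrality means that
\[
 z_1=\varpi^l\gamma_1\lambda^2\mu\quad\text{and}\quad z_2=\varpi^l\gamma_2\lambda\bar\mu^2
\]
lie in $R_l$. Comparing discriminants, the norm of $z_r$ has valuation $2(l-n_r)$, where
\[
 2n_1=2i+j-m,\qquad 2n_2=i+2j-m.
\]
These valuations lie between $0$ and $m$, and $i,j\le m$. So there are $O((m+1)^4)$ choices for $i$, $j$ and the ideals $z_rR_0$. They determine $\lambda R_0$ and $\mu R_0$.

If $m=0$, there is thus at most one pair of lattices. If it exists, we can choose its generators so that $\gamma_1,\gamma_2$ become units of norm $1$. These units form a $5$-divisible group, so the proof of Lemma~\ref{L:orbit} reduces $s$ to $s_D$ over $\breve\OO$. Conversely $s_D$ is integral. This proves the claims for $m=0$.

In general, the remaining choices form a torsor under $\mathcal U_i\times\mathcal U_j$. Here $\mathcal U_i=R_0^\times/R_i^\times$ is a connected commutative algebraic group over the residue field, of dimension $i$ and toric rank at most $1$. If $n_r>0$, then $z_r\in R_l$ forces $n_r\in\Z$ and $z_r\in\varpi^{l-n_r}R_{n_r}^\times$. With $n_r^+=\max(n_r,0)$, the solutions therefore lie in one coset of the kernel of
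\[
 \mathcal U_i\times\mathcal U_j\to\mathcal U_{n_1^+}\times\mathcal U_{n_2^+},\qquad(\lambda,\mu)\mapsto(\lambda^2\mu,\lambda\mu^{-2}).
\]
The exponent matrix has determinant $-5$. So this map is surjective, and its kernel has boundedly many components. The kernel has dimension
\[
 i+j-n_1^+-n_2^+\le i+j-\tfrac23(n_1+n_2)=\tfrac23m.
\]
A Frobenius-stable coset of it has $O(q^{2m/3})$ fixed points.
\end{proof}

Next we treat the part of $\mathcal F$ omitted from Theorem~\ref{T:counting}. Let $f^\infty=f_\Sigma\prod_{v\notin\Sigma}f_v$ on $Y(\A)$. Here $f_\Sigma$ is compactly supported where $D\in k_\Sigma^\times$, and $f_v$ is the indicator function of the integral points with $v(D)\le1$. We say that an $H(k)$-orbit \emph{appears} at $h$ if it contains an $s$ with $f^\infty(sh/B)\ne0$.

\begin{lemma}\label{L:cusp}
For large $B$, no trivial orbit appears in $\mathcal F(B^{3/20})$. Only $O(B^{79d/20+\eps})$ nontrivial orbits appear in the rest of $\mathcal F$.
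\end{lemma}

\begin{proof}
At the infinite places, $s_D/B$ and $s_{D/B^4}$ differ by a diagonal element with $t_1=t_2=B^{\pm1}$. Together with Lemma~\ref{L:lattices}, this shows that trivial orbits appear only where $t_1\asymp t_2\asymp B$.

Now let $s$ appear at $h\notin\mathcal F(T)$, where $T=B^{3/20}$. Let $k_\rho$ be the field cut out by $\rho$. For large $B$, the element $D$ has odd valuation at some $v\notin\Sigma$, so it is not a square in $k_\rho$.

Over $\bar k$, move $s$ to $s_D$ by an element of $H$. The basis vectors of $A_1$ and $A_2$ that are short in the cusp become elements $(\xi,\bar\xi)$ and $(\eta,\bar\eta)$ of $K\otimes\bar k=\bar k^2$. They are well defined up to the stabilizer $\{(\zeta,\zeta^{-2})\}$. So we may define elements of $k_\rho$ by
\begin{gather*}
 a_1=\xi\bar\xi,\qquad a_2=\eta\bar\eta,\qquad \xi^5=y+x\sqrt D,\\
 \xi^2\eta=u_1+x_1\sqrt D,\qquad \xi\bar\eta^2=u_2+x_2\sqrt D,\qquad r_1=\im(\xi\eta^3),\qquad r_2=\im(\xi^3\bar\eta).
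\end{gather*}
They are integral outside $\Sigma$ by Lemma~\ref{L:lattices}, and they have bounded denominators by compactness. At the infinite places, $|D|\asymp B^4$, while $\xi,\bar\xi\ll B/t_1$ and $\eta,\bar\eta\ll B/t_2$. The $a_i$ are values of anisotropic forms, so they are nonzero.

The class of $s$ is determined by $D$ and $(\xi/\bar\xi)^5$, which gives the Kummer class of its restriction to $k_\rho(\sqrt D)$. In particular it is trivial if $x=0$, or if $x_1=x_2=0$. In what follows, divisibility is taken away from $\Sigma$.

\emph{The case $\rho=1$.} By symmetry, assume that $t_1>T$. Then $y^2-Dx^2=a_1^5$, with $a_1\ll B^2/T^2$ and $0\ne x\ll B^3/T^5$. Fix $a_1$ and $x$, and let $\mf b$ be the ideal of largest norm with $\mf b\mid x$ and $\mf b^2\mid a_1^5$. Then $y$ lies in $O(B^\eps N\mf b)$ classes modulo $x^2$. At each infinite place it is within $O(B^2|x|)$ of $\pm a_1^{5/2}$, so each class contains $O(1+B^{2d}/|Nx|)$ values of $y$.

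We sum over $x$ divisible by $\mf b$ and $a_1$ divisible by $\rad\mf b$, and then use $\sum_{\mf b}1/N(\rad\mf b)\ll B^\eps$. The number of orbits is
\[
 \ll B^\eps\bigl((B^5/T^7)^d+(B^4/T^2)^d\bigr).
\]

\emph{The case $\rho\ne1$.} Now $t_1=t_2>T$. From the form of $\iota$, a generator of $\operatorname{Gal}(k_\rho/k)$ interchanges $a_1$ with $a_2$, and up to sign $x_1$ with $x_2$ and $r_1$ with $r_2$. So each of these pairs lies in a fixed lattice in a two-dimensional $k$-space, and $x_1x_2\ne0$. Their sizes are
\[
 a_i\ll P=B^2/T^2,\qquad x_i\ll B/T^3,\qquad r_i\ll P'=B^2/T^4.
\]
Multiplying the monomials gives
\begin{equation}\label{E:syz}
 u_2x_1-u_1x_2=a_1r_1,\qquad u_2x_1+u_1x_2=a_2r_2,\qquad a_2x_1^2-a_1x_2^2=r_1r_2.
\end{equation}
As $u_1^2-Dx_1^2=a_1^2a_2$, a solution of \eqref{E:syz} determines the orbit.

Fix $(x_1,x_2)$. Let $\mf b=(x_1,x_2)$, and let $\mf n$ be the part of $x_1x_2$ prime to $\mf b$. Both are ideals of $k$. We count the solutions in two ways. First, choosing $(a_1,a_2)$ and applying the divisor bound to $r_1r_2$ gives $O(B^\eps P^{2d})$.

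Second, choose $(r_1,r_2)$, necessarily with $\mf b^2\mid r_1r_2$. The difference of two solutions is then determined by $\lambda=x_2\Delta a_1/x_1=x_1\Delta a_2/x_2$, which lies in a fixed $k$-line. Since $\lambda^2=\Delta a_1\Delta a_2$, it has bounded denominator and size $O(P)$. The integrality of the $\Delta a_i$ and $\Delta u_i$ shows that $\lambda$ is divisible by $\mf n^2/\mf d$, where $\mf d=(\mf n,x_1,r_2)(\mf n,x_2,r_1)$. So there are $O(1+P^dN\mf d/N\mf n^2)$ solutions.

As $N(\mf n\mf b^2)\ll P'^d$, we can average over $(r_1,r_2)$ by residue classes modulo $\mf n\mf b^2$. The mean of $N\mf d\cdot\mathbf 1(\mf b^2\mid r_1r_2)$ is $O(B^\eps N\mf b^{-2})$. Thus each $(x_1,x_2)$ contributes
\[
 \ll B^\eps\min\Bigl(P^{2d},\ P'^{2d}+\frac{P'^{2d}P^d}{N(\mf{nb})^2}\Bigr)\ll B^\eps\Bigl(P'^{2d}+\frac{(P^{3/2}P')^d}{N(\mf{nb})}\Bigr).
\]
The sum of $1/N(\rad x_1x_2)$ over all $(x_1,x_2)$ is $O(B^\eps)$, so the number of orbits is
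\[
 \ll B^\eps\bigl((B^6/T^{14})^d+(B^5/T^7)^d\bigr).
\]
With $T=B^{3/20}$, both cases give the stated bound.
\end{proof}

\section{Proofs of Theorems~\ref{T:1},~\ref{T:2},~\ref{T:3},~\ref{T:4}}

\begin{proof}[Proof of Theorem~\ref{T:3}]
More generally, we let each $\mathcal L_v$ be any subset stable under $\pm1$, and let $n(\chi)$ count the nonzero classes in $\Sel(\chi)$. We show that $n(\chi)$ has average
\[
 c_{\mathcal L}=\prod_{v\in\Sigma}\frac{\#\mathcal L_v}{\#H^0(k_v,M\otimes\chi_v)}.
\]
At a finite place the unramified subgroup has the same order as $H^0$. So we may enlarge $\Sigma$, and we do so until the preceding sections apply and $\OO_\Sigma$ is principal.

Our characters are then the $\chi_D$, where $D\in\OO_\Sigma$ is squarefree, lies in a fixed coset of the squares in $k_\Sigma^\times$, and is taken modulo squares of units. The norm of the conductor is a constant times $\prod_{v\in\Sigma}|D|_v$. By the unit theorem and a partition of unity, it suffices to prove that
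\begin{equation}\label{E:goal}
 \sum_Dn(\chi_D)\,w(D/B^4)=(c_{\mathcal L}+o(1))\,B^{4d}\int w\cdot\prod_{v\notin\Sigma}(1-q_v^{-2})
\end{equation}
for each smooth, compactly supported $w\ge0$ on that coset. Indeed, without $n(\chi_D)$ and $c_{\mathcal L}$ this is the usual count of squarefree integers.

The group $H(k_\Sigma)$ acts properly where $D\in k_\Sigma^\times$, with finitely many orbits for each $D$. So we can choose $f_\Sigma\ge0$ such that $\int f_\Sigma(sh)\,dh$ equals $w(D(s))$ if the class of $s$ lies in $\prod\mathcal L_v$, and equals $0$ otherwise. After scaling $s$ by a $\Sigma$-unit, which does not affect \eqref{E:goal}, we may assume that its support is integral at the finite places. We then extend it to $S(k_\Sigma)$ so that it is admissible.

Let $f^\infty$ be as in Lemma~\ref{L:cusp}, and put $C_\Sigma=\prod_{v\notin\Sigma}\vol H(\OO_v)$. For large $B$, the stabilizers in $H(k)$ are trivial. Unfolding by \eqref{E:param}, and using Lemmas~\ref{L:lattices} and~\ref{L:cusp}, we get
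\begin{equation}\label{E:unfold}
 C_\Sigma\sum_Dn(\chi_D)\,w(D/B^4)=\int_{\mathcal F(B^{3/20})}\sum_{s\in Y(k)}f^\infty(sh/B)\,dh+o(B^{4d}).
\end{equation}
Both $D$ and the gauge form on $Y$ have degree $4$. So the pullback of that form under $(D,h)\mapsto s_Dh$ is a constant in $k^\times$ times $dD\,dh$, and the constant disappears by the product formula. Summing over the local orbits in \eqref{E:param} gives
\[
 \int_{Y(\A)}f^\infty=C_\Sigma\,c_{\mathcal L}\int w\cdot\prod_{v\notin\Sigma}(1-q_v^{-2}).
\]

Let $f^z$ be obtained from $f^\infty$ by replacing $f_v$ with $\sigma_v$ whenever $q_v>z$. This function is admissible and majorizes $f^\infty$, and $\int f^z\to\int f^\infty$ as $z\to\infty$. Theorem~\ref{T:counting} and \eqref{E:unfold} now give the upper bound in \eqref{E:goal}.

In particular, the classes unramified outside $\Sigma$ number $O(X)$ in total, over all $\chi$ of conductor norm at most $X$. For $v\notin\Sigma$, the group $H^1(k_v,M\otimes\chi)$ has order at most $25$. Hence, if $\mf f$ is an ideal prime to $\Sigma$ with $\omega(\mf f)$ prime factors,
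\begin{equation}\label{E:relax}
 \sum_{\chi\text{ of conductor norm}\,\le X}\#\{\text{classes unramified outside }\Sigma\text{ and }\mf f\}\ll25^{\omega(\mf f)}X.
\end{equation}

For the lower bound we estimate the contribution of $f^z-f^\infty$. It comes from those $D$ whose square part $\mf f^2$ is nontrivial and supported on primes of norm greater than $z$. Then $\chi_D$ has conductor norm $O(B^{4d}/N\mf f^2)$, and it arises from $O(1)$ such $D$ for each $\mf f$. The contributing classes are unramified outside $\Sigma$ and $\mf f$. If $v(\mf f)=m$, then by Lemma~\ref{L:lattices} the orbital integral of $\sigma_v$ is
\[
 \ll\sum_{0\le i\le m/2}q_v^{2i}\,\nu(\varpi^{-i}s)\ll b_v(m):=(m+1)^5q_v^{\frac23(m+\lfloor m/2\rfloor)}.
\]
We have $\sum_{m\ge1}b_v(m)q_v^{-2m}\ll q_v^{-4/3}$. By \eqref{E:relax}, the contribution of $f^z-f^\infty$ is
\[
 \ll B^{4d}\Bigl(\prod_{q_v>z}\bigl(1+O(q_v^{-4/3})\bigr)-1\Bigr),
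\]
uniformly in $z$. Letting $B\to\infty$ and then $z\to\infty$ proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Take $M=\Z/5\Z$, with the unramified condition everywhere. If $\chi$ cuts out $K$, restriction to $K$ and class field theory identify $\Sel(\chi)$ with $\operatorname{Hom}(\Cl(K/k),\Z/5\Z)$. In Theorem~\ref{T:3}, each split infinite place contributes $1/5$, and every other place contributes $1$. The last assertion holds because a nontrivial $5$-group has order at least $5$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:1} and~\ref{T:4}]
Dihedral quintic extensions correspond to pairs $(\chi,x)$, where $\chi\ne1$ is quadratic and $x\in H^1(k,\F_5(\chi))$ is nonzero and taken up to the action of $\F_5^\times$. Let $\Sigma$ contain the infinite places and those dividing $10$. We first count the pairs with $x$ unramified outside $\Sigma$. Away from $\Sigma$, the discriminant is then the square of the conductor of $\chi$.

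By \cite{DW}, the number of $\chi$ with given components at $\Sigma$, and with conductor of norm at most $T$ away from $\Sigma$, is asymptotic to
\[
 T\cdot2^{-\#\Sigma}\Res_{s=1}\zeta_k(s)\prod_{v\in\Sigma,\ v\nmid\infty}(1-q_v^{-1})\prod_{v\notin\Sigma}(1-q_v^{-2}).
\]
We apply the general form of Theorem~\ref{T:3}, taking $\mathcal L_v$ to be the classes that give a prescribed quintic algebra. Each local class consists of $5/\#H^0$ cocycles, that is, of homomorphisms $G_{k_v}\to D_5$ lifting $\chi_v$. Summing over the local choices gives
\[
 \frac14\Res_{s=1}\zeta_k(s)\prod_{v\mid\infty}m_v\prod_{v\in\Sigma,\ v\nmid\infty}(1-q_v^{-1})m_v\prod_{v\notin\Sigma}(1-q_v^{-2})\cdot X^{1/2}+o(X^{1/2}).
\]

Now let $\Sigma$ grow from a fixed set $\Sigma_0$. The constant converges, since $m_v=1+q_v^{-1}+O(q_v^{-2})$. Suppose that $x$ ramifies outside $\Sigma_0$ exactly at the primes dividing a squarefree ideal $\mf f$. Then $\chi$ is unramified at those primes, and $\mf f^4$ divides the discriminant. By \eqref{E:relax}, there are $O(25^{\omega(\mf f)}X^{1/2}N\mf f^{-2})$ such pairs. This is summable over $\mf f$, so Theorem~\ref{T:1} follows by dominated convergence.

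For Theorem~\ref{T:4}, choose $\rho'\colon G_k\to\F_5^\times$ whose square cuts out $k'$. The extensions in question correspond to the lines in the groups $H^1(k,\F_5(\rho'\chi))$ with $\chi^2=1$. Away from a finite set of places, their discriminants are given by the same rule as above. So the same argument applies, with $M=\F_5(\rho')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:genus}]
We use Ishida's theorem in the form given in \cite[Section 3]{MTT}. A non-cyclic quintic field $L$ has genus number one exactly when no prime $p\equiv1\pmod5$ is totally ramified in $L$, and $L\otimes\Q_5$ is not a totally ramified cyclic field.

For $p\equiv1\pmod5$ we have $m_p=1+p^{-1}+2p^{-2}$, and the last term comes from the totally ramified algebras. At $5$, the totally ramified algebras contribute $2\cdot5^{-4}$ for each of the two unramified $\chi_5$, and $2\cdot5^{-3}$ for each of the two ramified $\chi_5$. The others contribute $1+5^{-1}$. So $m_5=774/625$, of which the totally ramified cyclic fields account for $2/625$. The dominated convergence in the preceding proof allows us to impose all of these conditions at once.
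\end{proof}

\end{document}
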